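\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Av}{Av}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp radial Strichartz inequality]{The sharp Strichartz inequality for radial data in dimensions three, four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaussians are conjectured to maximize the Strichartz inequality
\[
\|e^{it\Delta}f\|_{L^{2+4/n}(\R\times\R^n)}\le C\|f\|_{L^2(\R^n)}.
\]
This is known for $n=1,2$, where the exponent is an even integer. We prove the conjecture for radial data when $n=3,4,5$, and we show that there are no other radial maximizers. Two sharp inequalities for arbitrary data follow. For $n=3,4$ we also prove, with no symmetry assumption, that a maximizer whose correlation with some Gaussian is at least $3/4$ is itself a Gaussian.
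\end{abstract}
\maketitle

\section{Introduction}

For $f\in L^2(\R^n)$, let $u=e^{it\Delta}f$, so that $iu_t+\Delta u=0$ and $u(0,\cdot)=f$. Strichartz \cite{St} proved that
\begin{equation}\label{str}
\int_{\R\times\R^n}|u(t,x)|^{q}\dd x\dd t\le C\,\|f\|_{L^2(\R^n)}^{q},\qquad q=2+\frac4n .
\end{equation}
A \emph{Gaussian} is a function $e^{A|x|^2+b\cdot x+c}$ with $A,c\in\C$, $b\in\C^n$ and $\Re A<0$. Foschi \cite{F} and Hundertmark--Zharnitsky \cite{HZ} showed that for $n=1,2$ the maximizers of \eqref{str} are exactly the Gaussians; for the constant when $n=2$ see also \cite{OT}. The same is conjectured in every dimension \cite[Conjecture 1.7]{HZ}.

Carneiro \cite{C} extended the argument of \cite{HZ} to even exponents in all dimensions, at the price of a different right hand side. Other proofs for $n\le2$ appear in \cite{BBCH,G1}. All of these arguments expand an even power of $|u|$, which is not possible for \eqref{str} when $n\ge3$. In that range maximizers exist, by work of Shao \cite{Sh}, and Gon\c{c}alves--Negro \cite{GN} proved that Gaussians are maximizers within a neighborhood of unspecified size. Recently Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO} found mixed-norm Strichartz inequalities for which Gaussians are not even local maximizers.

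Our main result is global. To our knowledge it is the first such result for \eqref{str} in these dimensions.

\begin{theorem}\label{thm1}
Let $n\in\{3,4,5\}$ and $q=2+4/n$. Every radial $f\in L^2(\R^n)$ satisfies
\begin{equation}\label{main}
\int_{\R\times\R^n}|u(t,x)|^{q}\dd x\dd t\le C_n\|f\|_{L^2(\R^n)}^{q},\qquad C_n=\frac12\Bigl(\frac{n}{n+2}\Bigr)^{n/2}.
\end{equation}
For $f\ne0$, equality holds if and only if $f$ is a radial Gaussian.
\end{theorem}

The exponents here are $10/3$, $3$ and $14/5$. The theorem yields two sharp inequalities for arbitrary data. Let $\mathcal Mu(t,x)$ be the root mean square of $u(t,\cdot)$ over the sphere $\{|y|=|x|\}$, and let $\Delta_S$ be the Laplacian of the unit sphere, acting in the angular variable.

\begin{corollary}\label{cor}
Let $n\in\{3,4,5\}$ and $q=2+4/n$. Every $f\in L^2(\R^n)$ satisfies
\begin{equation}\label{mix}
\int_{\R\times\R^n}(\mathcal Mu)^{q}\dd x\dd t\le C_n\|f\|_{L^2(\R^n)}^{q}
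\end{equation}
and, whenever the right hand side is finite,
\begin{equation}\label{ang}
\int_{\R\times\R^n}|u|^{q}\dd x\dd t\le C_n\Bigl\|\Bigl(1-\tfrac{4}{n(n-1)}\Delta_S\Bigr)^{1/2}f\Bigr\|_{L^2(\R^n)}^{q}.
\end{equation}
In each case the maximizers are exactly the radial Gaussians.
\end{corollary}

Sharp estimates in the radial-angular norm of \eqref{mix} were studied for the sphere in \cite{COS}.

\subsection{Maximizers without symmetry}
The second half of the proof of Theorem \ref{thm1} makes little use of radial symmetry. It shows that a large, explicit neighborhood of the Gaussians contains no other maximizer.

\begin{theorem}\label{thm3}
Let $n\in\{3,4\}$, and let $f$ maximize \eqref{str} over all of $L^2(\R^n)$. If
\[
|\langle f,g\rangle|\ge\tfrac34\,\|f\|_{L^2}\|g\|_{L^2}
\]
for some Gaussian $g$, then $f$ is a Gaussian.
\end{theorem}

For $n=3,4$ the full conjecture is thus reduced to a non-sharp lower bound for one inner product. We do not prove that bound, so the conjecture for general data remains open. Our estimates also do not reach $n\ge6$.

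Theorem \ref{thm1} is proved by estimating the largest squared inner product $T$ of a normalized maximizer with a normalized radial Gaussian. In Section 2 we interpolate between a weighted $L^2$ identity and a weighted $L^4$ inequality, and obtain $T>0.41$. In Section 3 we test the Euler--Lagrange equation against the nearest Gaussian. Holomorphy in time controls the resulting nonlinear term, and this excludes every remaining value except $T=1$.

Several ingredients come from earlier work. The $L^4$ inequality adapts the tensor product argument of \cite{HZ,C}, and its remainder term rests on a theorem of Kulikov \cite{K}. A related refinement for radial data in $\R^2$ is due to Gon\c{c}alves \cite{G2}. The $L^2$ identity is the radial case of the sharp Kato smoothing estimate \cite{Si}. The lens transform and the numbers in Lemma \ref{kappa} appear in the local analysis of \cite{GN,GNO}. Testing an Euler--Lagrange equation against the expected maximizer was used by Llinares \cite{L} for Hardy spaces of the disc.

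\section{Proof of Theorem \ref{thm1} - correlation with a Gaussian}

Throughout the paper $n\ge3$, and
\[
m=\frac n2,\qquad \theta=\frac1m,\qquad k=\frac q2=1+\theta,\qquad G(x)=\pi^{-n/4}e^{-|x|^2/2}.
\]
We write $(\mu)_j=\Gamma(\mu+j)/\Gamma(\mu)$, and $\Av$ denotes the mean over the circle $|\zeta|=1$. For the classical formulas on orthogonal polynomials used below, see \cite{Sz}.

Let $H=\frac12(-\Delta+|x|^2)$. Expand $f=\sum_{N\ge0}Gh_N$, where $H(Gh_N)=(N+m)Gh_N$, and put
\[
w(\zeta,x)=w_f(\zeta,x)=\sum_{N\ge0}\zeta^Nh_N(x).
\]
The constant term of this series is $h_0=\langle f,G\rangle$. The lens transform \cite{T} gives, for $|\tau|<\pi/2$,
\[
\bigl|u(\tfrac12\tan\tau,\,x/\cos\tau)\bigr|=(\cos\tau)^{m}\,G(x)\,|w(e^{-i\tau},x)|.
\]
Let $\gamma$ be the probability measure proportional to $G^q\dd x$, and let $\E=\int\Av(\cdot)\dd\gamma$. Since $w(-\zeta,-x)=w(\zeta,x)$ and $\int G^q=\pi^{-1}k^{-m}$, a change of variables yields
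\begin{equation}\label{lens}
\int_{\R\times\R^n}|u|^q\dd x\dd t=C_n\,\Phi(f),\qquad \Phi(f):=\E|w|^{q}.
\end{equation}
In particular $\Phi(G)=1$. The functional $\Phi$ is invariant under translations, modulations, unitary dilations, and multiplication by $e^{i(b|x|^2+c)}$ with $b,c\in\R$. These symmetries act transitively on the Gaussians of norm one. The last two types preserve radial functions and act transitively on the radial Gaussians of norm one.

For $\mu>0$ let $\mathrm d\rho_\mu=s^{\mu-1}e^{-s}\dd s/\Gamma(\mu)$ on $(0,\infty)$. The Laguerre polynomials
\[
\varphi_j^\mu=\bigl(j!/(\mu)_j\bigr)^{1/2}L_j^{(\mu-1)}
\]
form an orthonormal basis of $L^2(\rho_\mu)$. Given $\mu>1$ and a sequence with $\sum|a_j|^2=1$, define
\[
Z(\zeta,s)=\frac{s^\mu e^{-s}}{\Gamma(\mu)}\Bigl|\sum_{j\ge0}a_j\zeta^{2j}\varphi_j^\mu(s)\Bigr|^2,\qquad I_p=\int_0^\infty\Av (Z^p)\,\frac{\mathrm ds}{s^2},
\]
and, for $|z|<1$,
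\begin{equation}\label{defT}
F(z)=\sum_{j\ge0}a_j\Bigl(\frac{(\mu)_j}{j!}\Bigr)^{1/2}z^j,\quad U(z)=|F(z)|^2(1-|z|^2)^\mu,\quad T=\max U.
\end{equation}
By Cauchy--Schwarz, $U\le1$. Approximation by polynomials then shows that $U(z)\to0$ as $|z|\to1$, so the maximum exists.

\begin{lemma}\label{quartic}
Let $B_\mu=\Gamma(\mu-\frac12)/(2\sqrt\pi\,\Gamma(\mu))$. Then
\[
I_1=\frac1{\mu-1}\qquad\text{and}\qquad I_2\le B_\mu\Bigl(1-\frac{2\mu+1}{4\mu}(1-T)^2\Bigr).
\]
\end{lemma}

\begin{proof}
Since $L_j^{(\mu-1)}=\sum_{i\le j}L_i^{(\mu-2)}$, the squared norm of $L_j^{(\mu-1)}$ in $L^2(\rho_{\mu-1})$ is $\sum_{i\le j}(\mu-1)_i/i!=(\mu)_j/j!$. Equivalently,
\begin{equation}\label{kato}
\int_0^\infty(\varphi_j^\mu)^2\,s^{-1}\dd\rho_\mu=\frac1{\mu-1}\qquad(j\ge0).
\end{equation}
Parseval's identity in $\zeta$ now gives the value of $I_1$.

To bound $I_2$ we may assume, by Fatou's lemma and the continuity of $T$, that only finitely many $a_j$ are nonzero. Put
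\[
\Psi_N(s_1,s_2)=\sum_{i+j=N}a_ia_j\,\varphi_i^\mu(s_1)\varphi_j^\mu(s_2).
\]
By Parseval's identity and the duplication formula,
\begin{equation}\label{I2}
I_2=B_\mu\sum_{N}\int_0^\infty|\Psi_N(S/2,S/2)|^2\dd\rho_{2\mu-1}(S).
\end{equation}
Introduce the variables $S=s_1+s_2$ and $y=(s_1-s_2)/S$. In them, $\rho_\mu\otimes\rho_\mu$ is the product of $\rho_{2\mu}$ with the probability measure proportional to $(1-y^2)^{\mu-1}\dd y$ on $(-1,1)$. Let $p_J$ be the orthonormal polynomials of the latter measure. For $0\le J\le N$, let $e_{N,J}$ be the normalization in $L^2(\rho_\mu\otimes\rho_\mu)$ of
\[
p_J(y)\,S^J L_{N-J}^{(2\mu+2J-1)}(S).
\]
The $e_{N,J}$ are orthonormal, and $e_{N,J}$ is a polynomial of degree $N$ in $(s_1,s_2)$. Since $\Psi_N$ has degree at most $N$ and is orthogonal to all polynomials of lower degree, a dimension count gives
\[
\Psi_N=\sum_{J=0}^N b_{N,J}\,e_{N,J},\qquad \sum_{N,J}|b_{N,J}|^2=1.
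\]

For fixed $N$, the restrictions of the $e_{N,J}$ to $y=0$ are orthogonal in $L^2(\rho_{2\mu-1})$. Indeed, for $J<J'$ the inner product pairs $L_{N-J}^{(2\mu+2J-1)}$, under its own weight, with a polynomial of degree $(J'-J-1)+(N-J')<N-J$. By \eqref{kato} with parameter $2\mu+2J$, the squared norms of these restrictions are
\[
c_J=\frac{2\mu-1}{2\mu+2J-1}\,p_J(0)^2 .
\]
Set $\lambda=\mu-\frac12$. Then $p_J$ is the normalization of the Gegenbauer polynomial $C_J^{\lambda}$, whose squared norm is $\lambda(2\lambda)_J/((J+\lambda)J!)$, and $|C^\lambda_{2i}(0)|=(\lambda)_i/i!$. Hence
\[
c_{2i+1}=0,\qquad c_{2i}=\frac{(\frac12)_i\,(\mu-\frac12)_i}{i!\,(\mu)_i}.
\]
Thus $c_0=1$, and $c_J\le c_2=(2\mu-1)/(4\mu)$ for $J\ge1$. With $P=\sum_N|b_{N,0}|^2$, formula \eqref{I2} gives
\[
I_2\le B_\mu\Bigl(1-\frac{2\mu+1}{4\mu}(1-P)\Bigr).
\]
It remains to show that $P\le2T-T^2$.

The addition formula $L_N^{(2\mu-1)}(s_1+s_2)=\sum_{i+j=N}L_i^{(\mu-1)}(s_1)L_j^{(\mu-1)}(s_2)$ shows that $b_{N,0}$ is $(N!/(2\mu)_N)^{1/2}$ times the $N$th Taylor coefficient of $F^2$. Let $\mathrm d\nu=\pi^{-1}(1-|z|^2)^{-2}\dd A$ be hyperbolic area on the unit disc. Integrating in polar coordinates, we find
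\[
(\mu-1)\int U\dd\nu=1,\qquad (2\mu-1)\int U^2\dd\nu=P.
\]
Put $V(t)=\nu\{U>t\}$. Kulikov's theorem \cite[Theorem 2.1]{K} states that if $F$ is analytic in the disc and $U=|F|^2(1-|z|^2)^\mu$ tends to zero uniformly at the boundary, then $t^{1/\mu}(V(t)+1)$ is nonincreasing on $(0,\max U)$. Apply Chebyshev's integral inequality to this function and the increasing function $t$, with the weight $t^{-1/\mu}$ on $(0,T)$. We obtain
\[
\int_0^Tt\,(V(t)+1)\dd t\le\frac{\mu-1}{2\mu-1}\,T\int_0^T(V(t)+1)\dd t=\frac{T+(\mu-1)T^2}{2\mu-1}.
\]
The left side equals $P/(4\mu-2)+T^2/2$. Therefore $P\le2T-T^2$.
\end{proof}

Let $Y$ be a harmonic polynomial, homogeneous of degree $l$, with $\|GY\|_{L^2}=1$. Take $\mu=m+l$ and consider the unit vector
\begin{equation}\label{sector}
f(x)=G(x)Y(x)\sum_{j\ge0}a_j\varphi_j^{\mu}(|x|^2).
\end{equation}
The mean of $|w|^2$ over the sphere $|x|^2=s$ is $\Gamma(m)s^{-m}e^sZ$. The change of variables that gave \eqref{lens} therefore also gives
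\[
C_n^{-1}\int_{\R\times\R^n}(\mathcal Mu)^q\dd x\dd t=k^m\,\Gamma(m)^\theta I_k .
\]
By H\"older's inequality, $I_k\le I_1^{1-\theta}I_2^\theta$. Lemma \ref{quartic} then implies
\begin{equation}\label{holder}
\Bigl(C_n^{-1}\int(\mathcal Mu)^q\Bigr)^{m}\le\frac1{\eta_n}\Bigl(\frac{m-1}{\mu-1}\Bigr)^{m-1}\frac{B_\mu}{B_m}\Bigl(1-\frac{2\mu+1}{4\mu}(1-T)^2\Bigr),
\end{equation}
where $\eta_n=2\sqrt\pi\,(m-1)^{m-1}k^{-m^2}/\Gamma(m-\frac12)$. Explicitly,
\[
\eta_3=\sqrt{2\pi}\,(\tfrac35)^{9/4}>0.794,\qquad \eta_4=\tfrac{64}{81},\qquad \eta_5=2\sqrt\pi\,(\tfrac32)^{3/2}(\tfrac57)^{25/4}>0.795 .
\]

The radial case is $Y=1$, $\mu=m$. The generating function of the Laguerre polynomials shows that then $U(z)=|\langle f,g_z\rangle|^2$, where
\[
g_z(x)=(1-|z|^2)^{m/2}(1-\bar z)^{-m}\,G(x)\,e^{-\bar z|x|^2/(1-\bar z)}.
\]
Up to constant phases, the $g_z$ are all the radial Gaussians of norm one. So $T$ is the largest squared inner product of $f$ with such a Gaussian, and \eqref{holder} becomes
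\begin{equation}\label{overlap}
(1-T)^2\le\frac{2n}{n+1}\bigl(1-\eta_n\Phi(f)^m\bigr)\qquad(f\text{ radial},\ \|f\|_{L^2}=1).
\end{equation}

\section{Proof of Theorem \ref{thm1} - the Euler--Lagrange equation}

We begin with two lemmas that hold without radial symmetry. As $Y$ runs through an orthonormal basis of homogeneous harmonic polynomials, the functions $GY\varphi_j^{m+l}(|x|^2)$ form an orthonormal basis of $L^2(\R^n)$. They are eigenfunctions of $H$, with $N=2j+l$. Averaging in $\zeta$ and over spheres shows that this basis diagonalizes the form $f\mapsto\E|w_f|^2$. Denote the diagonal entries by $\kappa_{l,j}$.

\begin{lemma}\label{kappa}
With $N=2j+l$,
\begin{equation}\label{kap}
\kappa_{l,j}=k^{-N}\sum_{i=0}^j\binom ji\binom{j+l+m-1}{i}\theta^{2i}
=k^{-N}\Av\bigl[|1+\theta\zeta|^{2j}(1+\theta\zeta)^{l+m-1}\bigr].
\end{equation}
Moreover, $\kappa_{0,j}$ decreases with $j$.
\end{lemma}

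\begin{proof}
The measure $\gamma$ is the image of $G^2\dd x$ under $x\mapsto x/\sqrt k$. Hence $\kappa_{l,j}=k^{-l}\int\varphi_j^\mu(s/k)^2\dd\rho_\mu$, with $\mu=m+l$. The multiplication formula
\[
L_j^{(\mu-1)}(s/k)=k^{-j}\sum_{i=0}^j\binom{j+\mu-1}{i}\theta^iL_{j-i}^{(\mu-1)}(s)
\]
and orthogonality give the first equality. The second follows from the binomial series. When $l=0$ we may replace $(1+\theta\zeta)^{m-1}$ by its real part, which is positive because $(m-1)\arcsin(1/m)<\pi/2$. Since $|1+\theta\zeta|\le k$, the monotonicity follows.
\end{proof}

\begin{lemma}\label{nonlin}
Let $f\in L^2(\R^n)$ with $a=\langle f,G\rangle>0$. Put
\[
M=\E\bigl[|w|^{q-2}\,\Re w\bigr],\qquad v=\E|w-a|^2,\qquad D=\sqrt{(a^2+v/2)(a^2+v)} .
\]
Then
\begin{align}
M&\le a^{7/3}+\tfrac{10}9\,v^{3/4}\bigl(\tfrac9{25}(\Phi(f)-a^{10/3})\bigr)^{1/4}&&\text{if }n=3,\label{M3}\\
M&\le D&&\text{if }n=4,\label{M4}\\
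M&\le\tfrac15a+\tfrac45D+\frac v{360a^2}&&\text{if }n=5.\label{M5}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{str} and \eqref{lens}, all the quantities involved are continuous in $f$. We may therefore assume that $w$ is a polynomial. Write $X=\Re w$. Both $w-a$ and $(w-a)^2$ are holomorphic in $\zeta$ and vanish at $\zeta=0$, so both have mean zero. Consequently
\[
\E X=a,\qquad \E(X-a)^2=\frac v2,\qquad \E X^2=a^2+\frac v2,\qquad \E|w|^2=a^2+v .
\]
Cauchy--Schwarz gives $\E(|X||w|)\le D$, which proves \eqref{M4}.

For $n=5$ we claim the pointwise bound
\[
X|w|^{4/5}-\tfrac15X-\tfrac45|X||w|\le\frac{(X-a)^2}{180a^2}.
\]
If $X\ge0$, the left side is nonpositive by the inequality of arithmetic and geometric means. If $X=-y<0$, the right side is at least $1/180$, while the left side is at most $\frac15y-y^{9/5}-\frac45y^2$. This is negative for $y>1$, and at most $\frac15y-\frac95y^2\le1/180$ for $y\le1$. The claim follows, and applying $\E$ gives \eqref{M5}.

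For $n=3$, consider the measure
\[
\mathrm d\sigma=\pi^{-1}|\partial_\zeta w|^2\log(|\zeta|^{-2})\dd A(\zeta)\dd\gamma(x)\qquad\text{on }\{|\zeta|<1\}\times\R^n.
\]
Green's formula gives the Hardy--Stein identity
\[
\E\,\psi(w)-\psi(a)=\frac14\int(\Delta\psi)(w)\dd\sigma\qquad(\psi\in C^2(\C)).
\]
Taking $\psi(z)$ to be $|z|^2$, $|z|^{10/3}$ and $|z|^{4/3}\Re z$ in turn, we obtain
\[
v=\int\mathrm d\sigma,\quad \Phi(f)-a^{10/3}=\frac{25}9\int|w|^{4/3}\dd\sigma,\quad M-a^{7/3}\le\frac{10}9\int|w|^{1/3}\dd\sigma .
\]
H\"older's inequality now gives \eqref{M3}.
\end{proof}

Let $n\in\{3,4,5\}$. Let $\Lambda\ge1$ be the supremum of $\Phi$ over radial functions of norm one, and let $(f_i)$ be any maximizing sequence. We show in five steps that $f_i\to G$ after applying symmetries.

\medskip\noindent{\bf Step 1.} \emph{Normalization.}

Let $T_i$ be the number \eqref{defT} associated with $f_i$. After applying a symmetry we have $\langle f_i,G\rangle=\sqrt{T_i}$. The function $F$ associated with $f_i$ then satisfies
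\[
F(0)=\sqrt{T_i},\qquad |F(z)|^2\le T_i(1-|z|^2)^{-m}.
\]
Comparing the terms of first and second order at $z=0$, we see that the coefficients of $f_i$ satisfy
\[
a_1=0,\qquad |a_2|^2\le\frac{m}{2m+2}\,T_i .
\]
Let $v_i=\sum_{j\ge2}\kappa_{0,j}|a_j|^2$; this is the number $v$ of Lemma \ref{nonlin} for $f_i$.

Suppose that $T_i$ does not tend to $1$. Along a subsequence, $T_i\to T<1$ and $v_i\to v$. Write $v=\kappa(1-T)$. Lemma \ref{kappa} gives
\begin{equation}\label{vbound}
\kappa\le\kappa_{0,2},\qquad v\le\kappa_{0,3}(1-T)+(\kappa_{0,2}-\kappa_{0,3})\frac{m}{2m+2}\,T .
\end{equation}
Since $\Lambda\ge1$, inequality \eqref{overlap} gives $(1-T)^2\le2n(1-\eta_n)/(n+1)$. The table records the resulting bounds for $T$, together with the values from \eqref{kap} that we need.
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
n&T&\kappa_{0,2}&\kappa_{0,3}\\ \hline
3&>0.44&0.4656&0.3943\ldots\\
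4&>0.42&43/81&\\
5&>0.415&0.5810\ldots&0.5035\ldots
\end{array}
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{The Euler--Lagrange equation, tested against $G$.}

Write $w_i=w_{f_i}$. By H\"older's inequality, the linear functional
\[
L_i(g)=\E\bigl[|w_i|^{q-2}\overline{w_i}\,w_g\bigr]
\]
has norm at most $\Lambda$ on radial functions. Also $L_i(f_i)=\Phi(f_i)$. Its norm on the orthogonal complement of $f_i$ is therefore at most $(\Lambda^2-\Phi(f_i)^2)^{1/2}$, which tends to zero. Since $w_G=1$, it follows that
\[
\E\bigl[|w_i|^{q-2}\Re w_i\bigr]=\Re L_i(G)\longrightarrow\Lambda\sqrt T .
\]
Hence \eqref{M3}--\eqref{M5} hold with $a=\sqrt T$, with $M=\Lambda\sqrt T$, and with $\Lambda$ in place of $\Phi(f)$. We now derive a contradiction in each dimension.

\medskip\noindent{\bf Step 3.} \emph{The case $n=4$.}

From \eqref{M4} and $\Lambda\ge1$ we get $T\le(T+v/2)(T+v)$. Subtracting $T^2$ and dividing by $1-T$ leads to
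\begin{equation}\label{dim4}
T\le\frac{\kappa^2}{(1-\kappa)(2-\kappa)} .
\end{equation}
As $\kappa\le43/81$, this gives $T\le1849/4522<0.41$, contrary to \eqref{table}.

\medskip\noindent{\bf Step 4.} \emph{The case $n=3$.}

Inequality \eqref{M3} gives
\[
\frac{T^2(\Lambda-T^{2/3})^4}{\Lambda-T^{5/3}}\le\frac{400}{729}\,v^3 .
\]
The left side increases with $\Lambda\ge1$, so
\begin{equation}\label{dim3}
\kappa^3\ge R(T):=\frac{729}{400}\,\frac{T^2(1-T^{2/3})^4}{(1-T)^3(1-T^{5/3})} .
\end{equation}
The function $R$ is increasing on $(0,1)$. Indeed,
\[
R(e^{-6y})=\frac{729}{400}\,e^{-6y}\Bigl(\frac{\sinh2y}{\sinh3y}\Bigr)^3\frac{\sinh2y}{\sinh5y},
\]
and each nonconstant factor decreases for $y>0$. Direct evaluation gives
\begin{equation}\label{Rvalues}
R(0.44)>0.085>(0.43)^3,\qquad R(9/16)>0.114>(0.48)^3 .
\end{equation}
If $T\ge9/16$, then $\kappa>0.48$, contrary to $\kappa\le\kappa_{0,2}$. If $0.44<T<9/16$, then $\kappa>0.43$. But in that case $T/(1-T)<9/7$, and \eqref{vbound} gives
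\[
\kappa\le0.395+0.072\cdot\tfrac3{10}\cdot\tfrac97<0.423 .
\]

\medskip\noindent{\bf Step 5.} \emph{The case $n=5$.}

From \eqref{M5} and $\Lambda\ge1$ we get
\begin{equation}\label{dim5}
\sqrt T\le D+\frac v{288\,T}.
\end{equation}
Suppose first that $T\ge0.7$. Since $D\le T+\frac34v$, we find $\sqrt T-T\le0.755\,v$. Thus
\[
\frac{\sqrt T}{1+\sqrt T}\le0.755\,\kappa_{0,2}<0.44 .
\]
This is false, since the left side exceeds $0.45$.

Suppose next that $0.415\le T\le0.7$. Now we use
\[
D\le\tfrac9{16}(T+v/2)+\tfrac49(T+v).
\]
By \eqref{vbound} we have $v\le0.504-0.476\,T$. Then \eqref{dim5} gives
\[
\sqrt T\le1.007\,T+0.735\,v\le0.3705+0.658\,T .
\]
At $T=0.415$ the outer terms are $0.6442\ldots$ and $0.6435\ldots$, and at $T=0.7$ they are $0.8366\ldots$ and $0.8311$. So the inequality fails at both endpoints. By concavity of the square root, it fails on the whole interval.

\medskip
We conclude that $T_i\to1$ in each of the three dimensions. Thus $f_i\to G$ in $L^2$, and $\Lambda=\Phi(G)=1$. By \eqref{lens} this is \eqref{main}. If a radial $f$ of norm one gives equality, apply the argument to the constant sequence $f_i=f$. It shows that $f$ is the image of $G$ under a symmetry, and hence a Gaussian. Conversely, every radial Gaussian gives equality by invariance. This proves Theorem \ref{thm1}. \qed

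\section{Proofs of Corollary \ref{cor} and Theorem \ref{thm3}: general data}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f$ have the form \eqref{sector} with $l\ge1$. Then $B_\mu\le B_m$, and
\[
\Bigl(\frac{m-1}{\mu-1}\Bigr)^{m-1}\le\Bigl(1-\frac1m\Bigr)^{m-1}\le3^{-1/2}<\eta_n .
\]
By \eqref{holder}, such an $f$ satisfies \eqref{mix} with strict inequality. The case $l=0$ is Theorem \ref{thm1}.

A general $f$ is an orthogonal sum $\sum_Yf_Y$ of multiples of functions \eqref{sector}. The corresponding solutions satisfy $(\mathcal Mu)^2=\sum_Y(\mathcal Mu_Y)^2$. By the triangle inequality in $L^{q/2}$,
\[
\|\mathcal Mu\|_{L^q}^2\le\sum_Y\|\mathcal Mu_Y\|_{L^q}^2\le C_n^{2/q}\sum_Y\|f_Y\|_{L^2}^2 .
\]
This is \eqref{mix}. Equality forces every nonradial component to vanish, and Theorem \ref{thm1} then identifies $f$.

For \eqref{ang} we use Beckner's inequality \cite{B}. For normalized measure on $S^{n-1}$, and finite $q\ge2$ with $(n-3)q\le2(n-1)$, it states that
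\[
\|h\|_{L^q}^2\le\|h\|_{L^2}^2+\frac{q-2}{n-1}\|\nabla h\|_{L^2}^2 .
\]
Let $\Omega=(1-\frac4{n(n-1)}\Delta_S)^{1/2}$. Applying this inequality on each sphere gives $\|u\|_{L^q}\le\|\mathcal M\Omega u\|_{L^q}$. The operator $\Omega$ commutes with $e^{it\Delta}$ and fixes radial functions. Hence \eqref{ang} and its equality cases follow from \eqref{mix} applied to $\Omega f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\|f\|_{L^2}=1$ and $\Lambda=\Phi(f)\ge1$. Let $T$ now be the supremum of $|\langle f,g\rangle|^2$ over all Gaussians of norm one, so that $T\ge9/16$. The supremum is attained, because normalized Gaussians tend weakly to zero when $(A,b)$ leaves every compact subset of $\{\Re A<0\}\times\C^n$. After applying a symmetry we have $\langle f,G\rangle=\sqrt T$. Differentiating in $b$ and $A$ shows that $f$ is orthogonal to $x_1G,\dots,x_nG$ and to $(|x|^2-m)G$. These span the modes $(l,j)=(1,0)$ and $(0,1)$.

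We bound $\kappa_{l,j}$ on the remaining nonconstant modes. Those with $N\le3$ have
\[
\kappa_{2,0}=k^{-2},\qquad \kappa_{3,0}=k^{-3},\qquad \kappa_{1,1}=k^{-3}\bigl(1+(m+1)\theta^2\bigr).
\]
These are at most $0.456$ when $n=3$, and at most $14/27$ when $n=4$. For $N\ge4$, formula \eqref{kap} and the bound $|1+\theta\zeta|\le k$ give
\[
\kappa_{l,j}\le k^{-4}\Av|1+\theta\zeta|^{m+3}.
\]
We apply H\"older's inequality between
\[
\Av|1+\theta\zeta|^4=1+4\theta^2+\theta^4\quad\text{and}\quad\Av|1+\theta\zeta|^6=1+9\theta^2+9\theta^4+\theta^6 .
\]
The resulting bounds are
\[
(\tfrac35)^4(\tfrac{241}{81})^{3/4}(\tfrac{5005}{729})^{1/4}<0.476\quad(n=3),\qquad
(\tfrac23)^4(\tfrac{33}{16}\cdot\tfrac{245}{64})^{1/2}<0.56\quad(n=4).
\]

Suppose that $T<1$, and write $\E|w-\sqrt T|^2=\kappa(1-T)$. Then $\kappa<0.476$ when $n=3$, and $\kappa<0.56$ when $n=4$. The argument of Step 2, applied on all of $L^2(\R^n)$, gives $M=\Lambda\sqrt T$. So \eqref{dim3} and \eqref{dim4} follow from Lemma \ref{nonlin} as before. For $n=3$, \eqref{dim3} and \eqref{Rvalues} give $\kappa>0.48$. For $n=4$, \eqref{dim4} gives $T<1/2$. Both are contradictions. Hence $T=1$, and $f$ is a Gaussian.
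\end{proof}

\end{document}
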